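# The lateral Cauchy problem for the wave equation: explicit reconstruction from an arbitrarily small patch, and logarithmic stability up to the light cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit formula that recovers a solution of the wave equation at any point of an arbitrary domain, from Cauchy data on an arbitrarily small boundary patch and in optimal time. This removes the geometric restrictions in a theorem of Demchenko. For time-independent variable coefficients we prove logarithmic stability up to the characteristic boundary of the uniqueness region, where only log-log estimates were known. This answers a question of Filippas and Oksanen.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be open and connected. Let $S\neq\emptyset$ be a relatively open part of $\partial\Omega$, near each point of which $\Omega$ is, after a rotation, the subgraph of a smooth function. Nothing is assumed about $\partial\Omega\setminus S$. Let $\nu$ be the outward normal, and let $d(x)$ be the infimum of the lengths of paths in $\Omega$ from $x$ to $S$. Put
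$$\Sigma_T=S\times(-T,T),\qquad D_T=\{(x,t):x\in\Omega,\ |t|+d(x)<T\}.$$
The Cauchy data on $\Sigma_T$ determine a solution of the wave equation in $D_T$. This is the Holmgren–John theorem, extended to variable coefficients by Tataru [6].

### 1.1. Previous results

**Formulas.** Demchenko [1] treats subgraphs $\{y<Y(x')\}$ with $|Y|\le C_1+C_2|x'|$, $C_2<1$. His formula gives $u(x^*,t^*)$ from data on a patch containing the entire trace on $\partial\Omega$ of a cone with vertex $x^*$ and half-angle $45^\circ$. Arbitrarily small patches had been treated for flat boundaries, by Courant [5] and, in the half-plane, by Demchenko [2]. His later papers cover a laterally inhomogeneous half-plane [3] and planar domains with data on the whole boundary [4].

**Stability.** Suppose that $\|u\|_{H^1}\le1$ and that the data have size $\varepsilon$. Strictly inside the uniqueness region, Laurent and Léautaud [7] proved the $L^2$ bound $C/|\log\varepsilon|$; see also [8]. This rate is optimal [9]. On the whole region, the known bounds are negative powers of $\log|\log\varepsilon|$ [10, 11]. In particular, for $\partial_t^2-\Delta+q(x)$ observed on a ball, Filippas and Oksanen [11, Theorem 1.2] obtain $C(\log|\log\varepsilon|)^{-4/15}$. They leave open whether log-log stability is optimal there.

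### 1.2. New results: formulas

Write $x=(x',y)\in\mathbb R^{n-1}\times\mathbb R$. For $\rho>0$ and $0<h\le1$ define
$$a_h(k)=(1+hk)^{-\rho k/2},\qquad
w_h(x,t)=\frac1{2(2\pi)^{n-1}}\int_{\mathbb R^{n-1}}e^{ix'\cdot\xi}\,I_0\big(|\xi|\sqrt{y^2-t^2}\big)\,a_h(|\xi|)\,d\xi ,$$
where $I_0$ is the modified Bessel function.

Suppose a segment $[x^*,p)\subset\Omega$ meets $S$ transversally at $p$. Choose coordinates with $(x^*,t^*)=0$ and $p=(0,y_0)$, $y_0>0$. For every small $\rho$ there is a smooth $Y>0$ with $Y(0)=y_0$ such that
$$Z=\{|x'|\le\rho,\ 0\le y<Y(x')\}\subset\Omega,\qquad S_\rho=\{|x'|\le\rho,\ y=Y(x')\}\subset S.$$
Set
$$R_hu=\frac12\sum_\pm u(p,\pm y_0)+\int_{S_\rho}\int_{-y}^{y}(u\,\partial_\nu w_h-w_h\,\partial_\nu u)\,dt\,d\sigma .$$

**Theorem 1.** Every $C^2$ solution of $u_{tt}=\Delta u$ on $\{x\in\overline Z,\ |t|\le y\}$ satisfies
$$|u(x^*,t^*)-R_hu|\le Ch\|u\|_{C^2}.$$
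A uniform error $\varepsilon$ in the Cauchy data changes $R_hu$ by at most $e^{C/h}\varepsilon$. The constant $C$ depends only on $n$, $\rho$ and $\|Y\|_{C^2}$.

In the setting of [1], this uses the same time window and an arbitrarily small part of the patch. Taking $h=2C/|\log\varepsilon|$ gives total error $O(1/|\log\varepsilon|)$.

**Theorem 2.** Let $x^*\in\Omega$ be arbitrary and let $T>d(x^*)$. For every $C^2$ solution of $u_{tt}=\Delta u$ on $(\Omega\cup S)\times(t^*-T,t^*+T)$, the explicit formula (3) below recovers $u(x^*,t^*)$ from the Cauchy data on $S\times(t^*-T,t^*+T)$. If $T<d(x^*)$, these data do not determine $u(x^*,t^*)$.

### 1.3. New results: variable coefficients and stability

Let
$$P=\partial_t^2-\Delta_g+b\cdot\nabla+q,$$
where $g$ is a complete smooth metric on $\mathbb R^n$, $b$ is a smooth vector field and $q\in L^\infty$, all independent of $t$. Lengths, gradients and normals now refer to $g$. For a region $D$ with observed lateral part $\Sigma$, put
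$$\varepsilon(u)=\|u\|_{H^1(\Sigma)}+\|\partial_\nu u\|_{L^2(\Sigma)}+\|Pu\|_{L^2(D)}.$$

**Theorem 3.** Let $N\subset\Omega$ be open, with $\overline N$ a compact subset of $\Omega\cup S$. Let $r$ be smooth with $|\nabla r|=1$ near $\overline N$. Assume $r>0$ in $N$ and $r=0$ on $\partial N\cap\Omega$. Put
$$D=\{x\in N,\ |t|<r(x)\},\qquad \Sigma=\{x\in S\cap\overline N,\ |t|<r(x)\}.$$
Then for all $u\in C^2(\overline D)$ and $\tau\ge1$,
$$\|u(\cdot,0)\|_{L^2(N)}\le \frac C\tau\|u(\cdot,0)\|_{H^1(N)}+e^{C\tau}\varepsilon(u),\qquad
\|u\|_{L^2(D)}\le \frac C\tau\|u\|_{H^1(D)}+e^{C\tau}\varepsilon(u).$$

The main example is $S$ compact and $r=T-d$, as long as $\{d\le T\}$ avoids the cut locus and $\partial\Omega\setminus S$. Then $D$ is all of $D_T$.

**Corollary.** Let $\mathcal C=\{|x|<R,\ |t|<T\}$ and $\mathcal D=\{|t|<T,\ |t|+|x|<R+T\}$, and let $q=q(x)$ be bounded. If $u\in H^1(\mathcal D)$ and $f=(\partial_t^2-\Delta+q)u\in L^2(\mathcal D)$, then
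$$\|u\|_{L^2(\mathcal D)}\le\frac{C\|u\|_{H^1(\mathcal D)}}{\log\Big(1+\dfrac{\|u\|_{H^1(\mathcal D)}}{\|u\|_{L^2(\mathcal C)}+\|f\|_{L^2(\mathcal D)}}\Big)} .$$

The setting of [11] is $T=R/2$. So the log-log rate is not optimal: the optimal interior rate holds on the whole diamond.

The last theorem allows small patches, cut loci and caustics.

**Theorem 4.** Let $K\subset\Omega\cup S$ be compact. Suppose each $x\in K$ is joined to $S$ by a path of length $d(x)$ lying in $K$. Take $D=D_T$ and $\Sigma=\Sigma_T$. Then for all $u\in C^2(D_T\cup\Sigma_T)$ and $\tau\ge2$,
$$\|u\|_{L^2(D_T\cap\{x\in K\})}\le C\,\frac{\log\tau}\tau\,\|u\|_{H^1(D_T)}+e^{C\tau}\varepsilon(u).$$

The resulting modulus is $|\log\varepsilon|^{-1}\log|\log\varepsilon|=|\log\varepsilon|^{-1+o(1)}$. If $\Omega$ is bounded and smooth and $S=\partial\Omega$, one may take $K=\overline\Omega$ for every metric and every $T$.

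These estimates give a linear reconstruction with the same rates in inhomogeneous media (Section 5). Theorem 4 does not cover points whose shortest paths must touch $\partial\Omega\setminus S$. Theorem 2 covers such points, but we claim no logarithmic noise bound for formula (3).

**Sources of the methods.** Section 2 follows the scheme of [1], with the Gaussian replaced by a multiplier modelled on Lindelöf's summation method. Narrowly localized kernels for elliptic problems go back to Yarmukhamedov; see [12]. Transforming the time variable to prove unique continuation is an idea used by Robbiano [13]. We use a Sturm–Liouville transformation operator [14], which preserves light cones exactly, followed by a null multiplier as in [15]. Propagating exponentially precise low-frequency information, as in Section 4, is an idea of [7].

Functions are taken real. For complex ones, take real parts of Hermitian products in Lemma 2.

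## 2. The explicit formulas

Let $\kappa_h$ be the inverse Fourier transform of $a_h(|\xi|)$ on $\mathbb R^{n-1}$.

**Lemma 1.**

(a) $w_h$ is a smooth solution of the wave equation, and $w_h(x,\pm y)=\kappa_h(x')/2$.

(b) $\kappa_h$ is a radial probability density with $\int|x'|^2\kappa_h\,dx'=(n-1)\rho h$.

(c) For each $\bar y$ there is $C$ such that $|w_h|+|\nabla_xw_h|\le e^{C/h}$ when $|t|\le y\le\bar y$.

(d) If $|x'|=\rho$ and $|t|\le y$, then $|w_h|+|\nabla_{x'}w_h|\le Ch^2$.

*Proof.* (a) The multiplier $a_h$ decays faster than every exponential, so we may differentiate under the integral. The function $I_0(k\sqrt{y^2-t^2})$ is entire in $(y,t)$, equals $1$ at $t=\pm y$, and is annihilated by $\partial_y^2-\partial_t^2-k^2$.

(b) The Poisson formula in the right half-plane gives
$$k\log(1+hk)=\frac1\pi\int_0^\infty\frac{k^2}{k^2+s^2}\log(1+h^2s^2)\,ds .$$
Thus $k\log(1+hk)$ is a Bernstein function of $k^2$, and $a_h$ is a completely monotone function of $k^2$. By Bernstein's theorem, $\kappa_h$ is a probability mixture of centred Gaussians. The second moment follows from $a_h(k)=1-\frac{\rho h}2k^2+o(k^2)$.

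(c) The left side is at most $C\int_0^\infty(1+k)^ne^{k\bar y}a_h(k)\,dk$. We have $a_h\le1$. Also $a_h(k)\le e^{-(\bar y+1)k}$ for $k\ge C'/h$, with $C'$ independent of $h$. Split the integral at $C'/h$.

(d) Put $\alpha=(n-3)/2$, $R=|x'|$ and $\varsigma=\sqrt{y^2-t^2}$. The formula for radial Fourier transforms gives
$$w_h=c_nR^{-\alpha}\operatorname{Re}\int_0^\infty H^{(1)}_\alpha(kR)\,I_0(k\varsigma)\,a_h(k)\,k^{\alpha+1}dk .$$
The integrand is holomorphic in the first quadrant and bounded near $0$. For large $|k|$ in the closed quadrant, its modulus is at most
$$C|k|^{\alpha+1/2}\exp\Big(-\big(\tfrac\rho2\log|hk|-\varsigma\big)\operatorname{Re}k-\big(R-\tfrac{\pi\rho}4\big)\operatorname{Im}k\Big).$$
So for $R>\pi\rho/4$ we may rotate the contour to $k=is$. Since $H^{(1)}_\alpha(iz)=\frac2\pi i^{-\alpha-1}K_\alpha(z)$,
$$w_h=-\frac{2c_n}\pi R^{-\alpha}\int_0^\infty K_\alpha(sR)\,J_0(s\varsigma)\operatorname{Im}a_h(is)\,s^{\alpha+1}ds .$$
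Here $|J_0|\le1$, and
$$|\operatorname{Im}a_h(is)|=e^{\frac{\rho s}2\arctan(hs)}\,\Big|\sin\Big(\frac{\rho s}4\log(1+h^2s^2)\Big)\Big|\le\frac\rho4h^2s^3e^{\pi\rho s/4}.$$
The functions $K_\alpha(z)$ and $K_\alpha'(z)$ are $O(e^{-z})$ at infinity, and $\pi/4<1$. Hence $w_h$ and $\partial_Rw_h$ are $O(h^2)$ at $R=\rho$. ∎

**Proof of Theorem 1.** Write $w=w_h$, and let $e$ be the unit vector of the $y$-axis. On $\overline Z$ define
$$\mathcal J(x)=\int_{-y}^y(u\nabla w-w\nabla u)\,dt+\frac{\kappa_h(x')}2\sum_\pm u(x,\pm y)\,e .$$
Since $u\Delta w-w\Delta u=\partial_t(uw_t-wu_t)$, the divergence of the integral is
$$\sum_\pm\big[u(w_y\pm w_t)-w(u_y\pm u_t)\big]_{t=\pm y}=-\frac{\kappa_h}2\sum_\pm\partial_y\big[u(x,\pm y)\big],$$
by Lemma 1(a). Hence $\operatorname{div}\mathcal J=0$. By (d), the flux through the side $|x'|=\rho$ is $O(h^2\|u\|_{C^1})$. Up to this error, the divergence theorem gives
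$$\int_{|x'|\le\rho}\kappa_h\Big[u(x',0,0)-\frac12\sum_\pm u(x',Y,\pm Y)\Big]dx'=\int_{S_\rho}\int_{-y}^y(u\,\partial_\nu w-w\,\partial_\nu u)\,dt\,d\sigma. \tag{1}$$
By (b), Taylor's formula and Chebyshev's inequality,
$$\Big|\int_{|x'|\le\rho}\kappa_hf\,dx'-f(0)\Big|\le Ch\|f\|_{C^2}.$$
Applying this to the left side of (1) proves the error bound. The statement about noise follows from (c). ∎

**Proof of Theorem 2.** Choose a polygonal path $x^*=p_0,p_1,\dots,p_J$ of length less than $T$. It is to lie in $\Omega$ except for $p_J\in S$, where it is transversal. Let $e_j$ and $l_j$ be the direction and length of $[p_{j-1},p_j]$. Let $w_h^j$ be the kernel with axis $e_j$, and let
$$\Pi_j=\{l_je_j+\zeta':\zeta'\perp e_j,\ |\zeta'|\le\rho\}.$$
Set $h_1=h$, $\eta_j=e^{-1/h_j^2}$ and $h_{j+1}=\eta_j^2$. Write $\delta_jf(x,t)=[f(x+\eta_je_j,t)-f(x,t)]/\eta_j$. For $j<J$ define
$$\begin{aligned}A_jf(x,t)={}&\frac12\sum_\pm f(x+l_je_j,t\pm l_j)\\&+\int_{\Pi_j}\int_{-l_j}^{l_j}\Big[\partial_{e_j}w^j_{h_j}(\zeta,s)\,f(x+\zeta,t+s)-w^j_{h_j}(\zeta,s)\,\delta_jf(x+\zeta,t+s)\Big]ds\,d\zeta .\end{aligned}\tag{2}$$
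Let $A_Ju(x,t)$ be the functional $R_{h_J}u$ with origin $(x,t)$ and axis $e_J$. It involves only Cauchy data on $S$. We claim that for every sufficiently small fixed $\rho$,
$$u(x^*,t^*)=\lim_{h\to0}\,(A_1A_2\cdots A_Ju)(x^*,t^*). \tag{3}$$

For small $h$, the operator $A_j$ is evaluated only within distance $2j\rho$ of $p_{j-1}$. So for small $\rho$, all the tubes lie in a fixed compact subset of $\Omega\cup S$, and the final caps are uniformly smooth graphs in $S$. All the times involved lie in a compact subinterval of $(t^*-T,t^*+T)$.

Apply Theorem 1, with a flat cap when $j<J$, and use Lemma 1(c) for the error of the difference quotient. This gives
$$|u-A_ju|\le C(h_j+e^{C/h_j}\eta_j)\le C'h_j .$$
For $j<J$, the norm of $A_j$ between the relevant spaces of bounded functions is at most $e^{C/h_j}/\eta_j$. Thus $\|A_j\|h_{j+1}\le h_j$ for small $h$. Therefore every term of
$$u-A_1\cdots A_Ju=\sum_{j=1}^JA_1\cdots A_{j-1}(u-A_ju)$$
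is $O(h)$ at $(x^*,t^*)$, which proves (3).

If $T<d(x^*)$, take $u=\cos((t-t^*)\sqrt{-\Delta_{\rm Dir}})f$, where $f$ is a smooth bump supported very near $x^*$ and $f(x^*)=1$. By finite propagation speed, $u$ vanishes near $S$ for $|t-t^*|\le T$. ∎

## 3. Stability up to the light cone

The idea is to transform $Pu=0$ into a Klein–Gordon equation with a large negative squared mass, keeping the light cones and the initial value. An energy inequality then shows that the initial energy, which contains $-\tau^2\|u(\cdot,0)\|^2$, cannot be very negative.

### 3.1. The transformation

Fix $\lambda,z_0>0$. For $\tau\ge1$ let
$$m(z)=\tau^2e^{2\lambda z},\qquad0\le z\le z_0 .$$
Let $V=\mathcal T_\tau f$ be the solution of the one-dimensional Cauchy problem
$$V_{zz}-V_{tt}=m(z)V,\qquad V(t,0)=f(t),\quad V_z(t,0)=0. \tag{4}$$
Direct differentiation shows that
$$\mathcal T_\tau f(t,z)=\frac{f(t+z)+f(t-z)}2+\int_{-z}^zG(z,s)f(t+s)\,ds, \tag{5}$$
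where $G_{zz}-G_{ss}=mG$ and $G(z,\pm z)=\frac14\int_0^zm$. In the coordinates $\xi=(z+s)/2$, $\eta=(z-s)/2$, this Goursat problem reads
$$G(\xi,\eta)=\frac14\int_0^\xi m+\frac14\int_0^\eta m+\int_0^\xi\!\!\int_0^\eta m(\xi'+\eta')G(\xi',\eta')\,d\eta'd\xi' .$$
Let $\bar m=m(z_0)$. Picard iteration gives a smooth solution with
$$|G|\le\frac{\bar mz}4\sum_{j\ge0}\frac{(\bar m\xi\eta)^j}{j!^2}\le e^{C\tau}.$$
The integral equation gives a bound of the same form for $\nabla G$. Consequently, uniformly for $0<\ell\le z_0$,
$$\|\mathcal T_\tau f(t,\cdot)\|_{H^i(0,\ell)}\le e^{C\tau}\|f\|_{H^i(t-\ell,t+\ell)},\qquad i=0,1. \tag{6}$$

Let $P_z$ denote $P$ with $z$ in place of $t$. The operator $\mathcal T_\tau$ commutes with $\partial_t$ and with operators in $x$. So for each fixed $t$,
$$(P_z-m)\,\mathcal T_\tau u=\mathcal T_\tau(Pu). \tag{7}$$

### 3.2. The energy inequality

**Lemma 2.** Let $N\subset\Omega$ be open with $\overline N$ compact in $\Omega\cup S$. Let $r$ be smooth with $|\nabla r|=1$ near $\overline N$, and let $0<r\le z_0$ in $N$. Put $Q=\{x\in N,\ 0<z<r(x)\}$. Let $v\in C^2(\overline Q)$ satisfy $v_z(\cdot,0)=0$. Suppose that at each point of $\partial N\cap\Omega$, either $r=0$, or $v$ vanishes for all nearby $x$. If $\lambda$ is fixed large enough, then for all $\tau\ge1$,
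$$\begin{aligned}&\tau^2\|v(\cdot,0)\|_{L^2(N)}^2+\int_Q\big(v^2+|\nabla v+v_z\nabla r|^2\big)\\
&\quad\le C\Big(\|v(\cdot,0)\|^2_{H^1(N)}+\|(P_z-m)v\|^2_{L^2(Q)}+\tau^2\int_{S\cap\overline N}\int_0^{r}(v^2+v_z^2+|\nabla v|^2)\,dz\,d\sigma\Big).\end{aligned}$$
The choice of $\lambda$ and $C$ depends only on $z_0$ and on bounds for the coefficients of $P$ and the derivatives of $r$ on a neighbourhood of $\overline N$ of fixed size.

*Proof.* Let $X=\nabla r$, and put
$$\nabla'v=\nabla v-(Xv)X,\qquad L=\partial_z+X,\qquad\underline L=\partial_z-X.$$
Then $\Delta_gv=X^2v+(\Delta_gr)Xv+\operatorname{div}\nabla'v$.

We first remove the first-order term in the direction $X$. Let $\beta=\frac12(\langle b,X\rangle-\Delta_gr)$. Extend $X$ and $\beta$ smoothly, with compact support, from a neighbourhood of $\overline N$, and let $\Phi_s$ be the flow of $X$. Since $Xr=1$, the function
$$\mu(x)=\int_0^{r(x)}\beta(\Phi_{-s}x)\,ds$$
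satisfies $X\mu=\beta$ near $\overline N$. Hence
$$e^{-\mu}P_ze^{\mu}=\underline LL-\operatorname{div}\nabla'+\tilde b\cdot\nabla'+\tilde q$$
with bounded $\tilde b$ and $\tilde q$. Replacing $v$ by $e^{-\mu}v$ only changes the constant in the claim, so we may assume that $P_z$ has this form. Put $F=(P_z-m)v$.

Since $\nabla^2r(X,\cdot)=0$,
$$2\langle\nabla Lv,\nabla'v\rangle=L|\nabla'v|^2+2\nabla^2r(\nabla'v,\nabla'v).$$
Multiplying the equation by $2Lv$ therefore gives
$$\begin{aligned}2Lv\,(F-\tilde b\cdot\nabla'v-\tilde qv)={}&\underline L\big((Lv)^2\big)+L\big(|\nabla'v|^2-mv^2\big)-2\operatorname{div}(Lv\,\nabla'v)\\&+m'v^2+2\nabla^2r(\nabla'v,\nabla'v).\end{aligned}$$
Define
$$\begin{aligned}E&=(Lv)^2+|\nabla'v|^2+mv^2,\\ J^0&=(Lv)^2+|\nabla'v|^2-mv^2,\\ \mathbf J&=\big(-(Lv)^2+|\nabla'v|^2-mv^2\big)X-2Lv\,\nabla'v .\end{aligned}$$
Use $Xf=\operatorname{div}(fX)-f\Delta_gr$ and $m\ge1$. The identity yields
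$$\partial_zJ^0+\operatorname{div}\mathbf J+m'v^2\le C_0E+F^2,$$
with $C_0$ independent of $\lambda$ and $\tau$. Our choice $m'=2\lambda m$ gives $\lambda J^0+m'v^2=\lambda E$. Thus for $\lambda\ge C_0+1$,
$$\partial_z(e^{-\lambda z}J^0)+\operatorname{div}(e^{-\lambda z}\mathbf J)+e^{-\lambda z}E\le F^2 .$$

Integrate over $0<z<r(x)$, and put $\mathbf Y(x)=\int_0^{r(x)}e^{-\lambda z}\mathbf J\,dz$. We obtain
$$e^{-\lambda r}\big(J^0-\langle\mathbf J,X\rangle\big)\big|_{z=r}-J^0|_{z=0}+\operatorname{div}\mathbf Y+\int_0^re^{-\lambda z}E\,dz\le\int_0^rF^2dz .$$
The first term is nonnegative, because $J^0-\langle\mathbf J,X\rangle=2(Lv)^2$. Since $v_z=0$ at $z=0$, we have $J^0|_{z=0}=|\nabla v|^2-\tau^2v^2$.

The field $\mathbf Y$ vanishes on $\partial N\cap\Omega$. Its extension by zero is therefore locally Lipschitz and compactly supported in $\Omega\cup S$. Integrating in $x$ gives
$$\tau^2\int_Nv(\cdot,0)^2+\int_Qe^{-\lambda z}E\le\int_N|\nabla v(\cdot,0)|^2+\int_QF^2+\int_{S\cap\overline N}|\mathbf Y|\,d\sigma .$$
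Finally, $(Lv)^2+|\nabla'v|^2=|\nabla v+v_zX|^2$. ∎

**Proof of Theorem 3.** Let $z_0=\max_{\overline N}r$ and $v(x,z)=\mathcal T_\tau u(x,0,z)$. By (5), $v$ is defined on $\overline Q$. By (4), $v(\cdot,0)=u(\cdot,0)$ and $v_z(\cdot,0)=0$. By (6) and (7), the last two terms in Lemma 2 are at most $e^{C\tau}\varepsilon(u)^2$. This proves the first estimate.

Apply that estimate at each time $t$, with $r-|t|$ in place of $r$ and $N\cap\{r>|t|\}$ in place of $N$. The constants are uniform in $t$. Squaring and integrating in $t$ proves the second estimate. ∎

**Proof of the Corollary.** Put $\varepsilon=\|u\|_{L^2(\mathcal C)}+\|f\|_{L^2(\mathcal D)}$. Let $\tau$ be large and $\delta=1/\tau$. Let $u_\delta$ be the mollification of $u$ in $t$ with a kernel supported in $(-\delta,\delta)$. Then
$$(\partial_t^2+\Delta)u_\delta=2\partial_t^2u_\delta+qu_\delta-f_\delta .$$
By interior elliptic estimates, $u_\delta\in H^2_{\rm loc}$, and its $H^2$ norm on $\{|x|<R-\delta,\ |t|<T-2\delta\}$ is at most $C\delta^{-2}\varepsilon$. The trace theorem bounds its Cauchy data on the side of this cylinder.

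By density, Theorem 3 applies to $u_\delta$ with $\Omega=\{|x|>R-\delta\}$ and $r=R+T-3\delta-|x|$, with uniform constants. Also $\|u-u_\delta\|_{L^2}\le\delta\|u_t\|_{L^2}$. Hence
$$\|u\|_{L^2(\mathcal D')}\le C\tau^{-1}\|u\|_{H^1(\mathcal D)}+e^{C\tau}\varepsilon,$$
where $\mathcal D'=\{|t|<T-2\delta,\ |t|+|x|<R+T-3\delta\}$.

We have $\mathcal D'\supset\theta\mathcal D$ with $\theta=1-3\delta/T$. By convexity, $\|u-u(\theta\,\cdot)\|_{L^2(\mathcal D)}\le C\delta\|u\|_{H^1(\mathcal D)}$. So the same estimate holds on $\mathcal D$.

If $\|u\|_{H^1}/\varepsilon$ is large, take $\tau=(2C)^{-1}\log(\|u\|_{H^1}/\varepsilon)$, letting $\tau\to\infty$ when $\varepsilon=0$. Otherwise the claim is trivial. ∎

## 4. Proof of Theorem 4

We apply Lemma 2 along a chain of balls whose length is bounded independently of $\tau$. The next lemma lets us restart the argument without losing time.

### 4.1. An extension lemma

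Fix an even $\psi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$. Let $\Psi_\tau$ be the Fourier multiplier $\psi(\omega/\tau)$ in $t$. We use the elementary fact that a multiplier $A\in H^1(\mathbb R)$ has a kernel of $L^1$ norm at most $C\|A\|_{H^1}$. In the lemma, functions take values in an arbitrary Hilbert space, and the constants depend only on $\lambda$, $z_0$ and $\psi$.

**Lemma 3.** (a) Let $a\ge0$ and $1/\tau\le\ell\le z_0$. Let $f$ be smooth on $[-a-\ell,a+\ell]$, and put
$$\mathcal N=\max_{i\le2}\ \sup_{|t|\le a}\|\mathcal T_\tau f^{(i)}(t,\cdot)\|_{L^2(0,\ell)} .$$
Then $f$ has a bounded continuous extension $F$ to $\mathbb R$ with
$$\|F\|_\infty+e^{\ell\tau/2}\|\Psi_\tau F\|_\infty\le C\tau^5\mathcal N .$$

(b) There is $c_0>0$ such that for $1\le\tau'\le c_0\tau$ and every bounded continuous $F$,
$$\sup_{t\in\mathbb R,\ 0\le z\le z_0}\|\mathcal T_{\tau'}F(t,z)\|\le C\tau^2\|F\|_\infty+e^{C\tau'}\|\Psi_\tau F\|_\infty .$$

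*Proof.* For fixed $z$, the operator $\mathcal T_\tau$ is convolution with a compactly supported measure. Its multiplier $\phi(z,\omega)$ solves
$$\phi_{zz}=(m-\omega^2)\phi,\qquad\phi(0,\omega)=1,\quad\phi_z(0,\omega)=0 .$$

(a) Read (4) as an evolution in $t$, namely $V_{tt}=V_{zz}-mV$. Its energy
$$\int_0^\ell\big(\|V_t\|^2+\|V_z\|^2+m\|V\|^2\big)\,dz$$
is positive. For $V=\mathcal T_\tau f$ and $|t|\le a$, the energy is at most $C\tau^4\mathcal N^2$, because
$$V_z=\int_0^z(V_{tt}+mV)\,dz'. \tag{8}$$

Let $W=V$ for $|t|\le a$. For $\pm t\ge a$, let $W$ be the finite-energy solution on $0<z<\ell$ with Neumann conditions at both ends and the Cauchy data of $V$ at $t=\pm a$. Conservation of energy and the Sobolev inequality on $(0,\ell)$ show that $W$ is continuous and $\|W\|_\infty\le C\tau^3\mathcal N$.

Put $F=W(\cdot,0)$. By finite propagation speed, $W=V$ wherever $|t|+z\le a+\ell$, so $F$ extends $f$. Uniqueness for (4), applied after mollifying in $t$, gives $W=\mathcal T_\tau F$.

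For $|\omega|\le\tau/2$, the function $\phi$ is increasing in $z$, and $\phi\ge\cosh(\tau z/2)$. The Wronskian identity
$$\partial_z(\phi_\omega/\phi)=-2\omega\,\phi^{-2}\int_0^z\phi^2$$
gives $|\phi_\omega|\le C\tau\phi$. So $B(\omega)=\psi(\omega/\tau)/\phi(\ell,\omega)$ satisfies $\|B\|_{H^1}\le C\tau^2e^{-\ell\tau/2}$. Since $\Psi_\tau F=B(D_t)W(\cdot,\ell)$, part (a) follows.

(b) Now let $m$, $\phi$ and $G$ correspond to $\tau'$. Choose $c_0$ so that $m\le\tau^2/32$. For $|\omega|\ge\tau/4$ we then have $\omega^2-m\ge\omega^2/2$. Since $m$ increases, any solution of $y''+(\omega^2-m)y=f_0$ satisfies
$$\frac d{dz}\big(y'^2+(\omega^2-m)y^2\big)^{1/2}\le|f_0| .$$
Apply this to $\phi$, and then to $\phi_\omega$ with $f_0=-2\omega\phi$. It gives $|\phi|+|\phi_\omega|\le C$. Moreover,
$$\phi-\cos\omega z=\omega^{-1}\int_0^z\sin(\omega(z-s))\,m(s)\phi(s,\omega)\,ds .$$
Hence $A=(1-\psi(\omega/\tau))(\phi-\cos\omega z)$ satisfies $\|A\|_{H^1}\le C\tau^2$. By (5),
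$$\mathcal T_{\tau'}F(t,z)=\frac12\sum_\pm F(t\pm z)+A(D_t)F(t)+\int_{-z}^zG(z,s)\,\Psi_\tau F(t+s)\,ds ,$$
which proves (b). ∎

### 4.2. The chain of balls

Let $\operatorname{dist}$ and $B(\cdot,\cdot)$ denote distance and balls in $(\mathbb R^n,g)$. By compactness we can fix $\rho>0$ with the following properties.

- The closed $5\rho$-neighbourhood of $K$ meets $\partial\Omega$ only in $S$, and the injectivity radius there exceeds $4\rho$.
- For $p\in K\cap S$, the ball $B(\exp_p(\rho\nu),\rho)$ does not meet $\Omega$.

Take $z_0=2\rho$. Fix $\lambda$ so that Lemma 2 holds uniformly for $r=\text{const}-\operatorname{dist}(\cdot,x_0)$ on the annuli $3\rho/4\le\operatorname{dist}(\cdot,x_0)\le3\rho$, for all $x_0$ within distance $\rho$ of $K$.

Let $\delta=A\tau^{-1}\log\tau$, where $A\ge1$ will be chosen later. It suffices to treat large $\tau$. With $C_1$ the constant in (6), put
$$M=\|u\|_{H^1(D_T)}+e^{C_1\tau}\varepsilon(u).$$

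Fix $x\in K$ with $d(x)\le T-5\delta$. Its shortest path in $K$ is a geodesic normal to $S$. Extend it outwards to a unit-speed geodesic $\gamma$ with $\gamma(\rho)\in S$ and $\gamma(\rho+d(x))=x$. Choose
$$0=s_0<s_1<\dots<s_J=d(x)+2\delta,$$
with $s_1\le\rho$ and all later steps equal to $\rho$. Then $J\le J_*:=\lceil T/\rho\rceil$. Put
$$x_j=\gamma(s_j),\qquad B_j=\Omega\cap B(x_j,\rho),\qquad T_j=T-s_j-\frac{j+1}\tau .$$
For large $\tau$,
$$B_0=\emptyset,\qquad B_J\supset\Omega\cap B(x,2\delta),\qquad T_J\ge T-d(x)-3\delta\ge2\delta .$$
We also have
$$d(y)\le\operatorname{dist}(y,x_j)+s_j-\rho\qquad\text{for }y\in\Omega\cap B(x_j,3\rho). \tag{9}$$
To see this, travel from $y$ to $x_j$ and then back along $\gamma$ to $x_0$. The last stretch of length $\rho$ lies outside $\Omega$, and the first exit from $\Omega$ is through $S$.

For $j<J$ define
$$\ell_j=\min(2\rho,T_j),\qquad\ell_j'=\ell_j-(T_j-T_{j+1}).$$
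Then $\ell_j'\ge\min(\rho/2,T_{j+1})$. So $\ell'_j\ge\rho/2$ if $j+1<J$, and $\ell'_{J-1}\ge\delta$.

### 4.3. Propagation

For $\beta\in C_c^\infty(-1,1)$, let $u_\beta$ be the convolution of $u$ in $t$ with $\tau\beta(\tau t)$. Note that $\partial_tu_\beta=\tau u_{\beta'}$. We write $\mathcal Q\preceq M$ if, for every $\beta$, the quantity $\mathcal Q$ is at most $C_\beta\tau^CM$ for large $\tau$, with constants independent of $u$, $x$ and $A$.

Let $\tau_j=c^j\tau$, where $0<c\le\min(c_0,1)$ is so small that $Cc\le\rho/4$ for the constant $C$ of Lemma 3(b). Consider two statements.

**$(G_j)$** For $0\le z\le2\rho$ and $|t|+z\le T_j$, uniformly, $\|\mathcal T_{\tau_j}u_\beta(\cdot,t,z)\|_{H^1(B_j)}\preceq M$.

**$(H_j)$** The function $u_\beta:[-T_{j+1},T_{j+1}]\to H^1(B_{j+1})$ has a bounded continuous extension $F$ with
$$\|F\|_\infty+e^{\ell_j'\tau_j/2}\|\Psi_{\tau_j}F\|_\infty\preceq M .$$

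These functions are well defined by (9). Statement $(G_0)$ is trivial. If $j+1<J$, then $(H_j)$ implies $(G_{j+1})$, by Lemma 3(b), formula (5) and $\ell_j'\ge\rho/2$. It remains to show that $(G_j)$ implies $(H_j)$.

Fix $|t|\le T_j-\ell_j$ and let $V=\mathcal T_{\tau_j}u_\beta(\cdot,t,\cdot)$. Put
$$r=\ell_j+\rho-\tau^{-1}-\operatorname{dist}(\cdot,x_j),\qquad N=\Omega\cap\{0<r<\ell_j\}.$$
Let $\chi$ vanish near $\overline{B(x_j,\rho-1/\tau)}$ and equal $1$ outside $B(x_j,\rho)$, with derivatives of order $i$ bounded by $C\tau^i$. Apply Lemma 2, with parameter $\tau_j$, to $v=\chi V$.

By (5) and (9), the values $u(y,t')$ that enter satisfy $|t'|+d(y)\le T_j+s_j<T$. Each term on the right of Lemma 2 has square root $\preceq M$, for the following reasons.

- The initial term is bounded by a power of $\tau$ times $\|u\|_{H^1(D_T)}$, because of the mollification.
- The boundary term and $\chi\mathcal T_{\tau_j}(Pu)_\beta$ are bounded by (6).
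- The remaining source $[P,\chi]V$ involves only $V$ and $\nabla V$ on $B_j$, and is bounded by $(G_j)$.

Thus
$$\|v\|_{L^2(Q)}+\|\nabla v+v_z\nabla r\|_{L^2(Q)}\preceq M .$$
Using this for $\beta$ and $\beta''$ in (8) gives $\|v_z\|_{L^2(Q)}\preceq M$. Hence also $\|\nabla v\|_{L^2(Q)}\preceq M$.

On $B_{j+1}\setminus B_j$ we have $\chi=1$ and $r>\ell_j'$. Together with $(G_j)$, this gives
$$\|V\|_{L^2(0,\ell_j';H^1(B_{j+1}))}\preceq M .$$
Apply Lemma 3(a) with parameter $\tau_j$, $a=T_j-\ell_j$ and $\ell=\ell_j'$, using the last bound for $\beta$, $\beta'$ and $\beta''$. Here $\ell\ge1/\tau_j$ for large $\tau$, and $a+\ell=T_{j+1}$. This proves $(H_j)$. By induction, $(H_{J-1})$ holds.

### 4.4. The estimate away from a layer of width $O(\delta)$

Fix $\beta\ge0$ with $\int\beta=1$. Let $\tau_*=c^{J_*}\tau$ and $k=\lfloor\delta\tau_*/12\rfloor$. Let $\Theta$ be the $k$-fold convolution of the uniform probability density on $[-\delta/k,\delta/k]$. It is supported in $[-\delta,\delta]$, and
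$$\widehat\Theta(\omega)=\Big(\frac{\sin(\delta\omega/k)}{\delta\omega/k}\Big)^k .$$
For $|\omega|\ge\tau_*/4$, both $\widehat\Theta$ and $\widehat\Theta'$ are $O\big((\tau_*/(12|\omega|))^{k-1}\big)$. Hence
$$\|(1-\psi(\cdot/\tau_{J-1}))\widehat\Theta\|_{H^1}\le C\tau3^{-k}.$$
The extension $F$ from $(H_{J-1})$ therefore satisfies
$$\|\Theta*F\|_\infty\le C\tau^C\big(3^{-k}+e^{-\delta\tau_*/2}\big)M\le C\tau^{-n-1}M,$$
once $A$ is fixed large enough. So $\tilde u=\Theta*u_\beta$, which does not depend on $x$, satisfies
$$\|\tilde u(\cdot,t)\|_{L^2(\Omega\cap B(x,2\delta))}\le C\tau^{-n-1}M\qquad\text{for }|t|\le T-d(x)-4\delta. \tag{10}$$

Take a $\delta$-net of $K$ with $O(\tau^n)$ points. The function $d$ is locally Lipschitz on $\Omega\cup S$. So for $\delta'=C_2\delta$, with $C_2$ a large constant, the cylinders (10) centred at the net points with $d\le T-5\delta$ cover
$$U=\{(y,t):y\in\Omega,\ \operatorname{dist}(y,K)<\delta,\ |t|+d(y)<T-\delta'\}.$$
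Thus $\|\tilde u\|_{L^2(U)}\le CM/\tau$. Since $\|u-\tilde u\|_{L^2(U)}\le2\delta\|u_t\|_{L^2(D_T)}$, we conclude that
$$\|u\|_{L^2(U)}\le C\delta M. \tag{11}$$

### 4.5. The layer

First consider $x\in K$ with $R:=T-d(x)\ge2\delta'$. In the variable $t$ we have
$$\|u(x,\cdot)\|_{L^2(-R,R)}\le C\|u(x,\cdot)\|_{L^2(-R+\delta',R-\delta')}+C\delta'\|u_t(x,\cdot)\|_{L^2(-R,R)} .$$
By (11), these points contribute at most $C\delta M$.

Now let $(x,t)\in D_T$ with $x\in K$ and $d(x)>T-2\delta'$. For small $\delta$, such $x$ stay a fixed distance from $\partial\Omega$. For $0<s\le2\delta'$, move $x$ a distance $s$ towards $S$ along its shortest path in $K$, and call the result $x(s)$. Let $\mathcal B_s$ be the Euclidean ball of radius $c's$ about $(x(s),t)$. If the constant $c'$ is small, then $|t|+d<T-s/2$ on $\mathcal B_s$, so $\mathcal B_s\subset D_T$, and moreover $\mathcal B_{2\delta'}\subset U$.

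The $s$-derivative of the mean of $u$ over $\mathcal B_s$ is at most $C$ times the mean of $|\nabla_{x,t}u|$ there. Let $\mathcal A_s$ denote averaging over the Euclidean ball of radius $Cs$ centred at the given point. With $C$ large, that ball contains $\mathcal B_s$. Hence
$$|u(x,t)|\le C\mathcal A_{2\delta'}(1_U|u|)(x,t)+C\int_0^{2\delta'}\mathcal A_s\big(1_{D_T}|\nabla_{x,t}u|\big)(x,t)\,ds .$$
Each $\mathcal A_s$ is a contraction on Euclidean $L^2$, and the Euclidean and Riemannian norms are comparable near $K$. By (11), these points also contribute at most $C\delta M$. Theorem 4 follows. ∎

## 5. Reconstruction in inhomogeneous media

In the setting of Theorem 3 or 4, let
$$\Lambda u=(u|_\Sigma,\ \partial_\nu u|_\Sigma,\ Pu)\in H^1(\Sigma)\times L^2(\Sigma)\times L^2(D).$$
Let $\mathcal X$ be the Hilbert completion of the admissible functions for which $\|u\|_{\mathcal X}^2=\|u\|_{H^1(D)}^2+\|\Lambda u\|^2$ is finite. The space-time estimates of both theorems extend to $\mathcal X$ by continuity.

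Suppose $Pu=0$ and $\|u\|_{\mathcal X}\le1$. Suppose the measured data $\mathbf y=(f_0,f_1,0)$ satisfy $\|\mathbf y-\Lambda u\|\le\varepsilon$, with $\varepsilon$ small. The Tikhonov approximation
$$u_\varepsilon=(\varepsilon^2+\Lambda^*\Lambda)^{-1}\Lambda^*\mathbf y$$
minimizes $\|\Lambda v-\mathbf y\|^2+\varepsilon^2\|v\|_{\mathcal X}^2$. Comparison with $v=u$ gives $\|u_\varepsilon-u\|_{\mathcal X}\le3$ and $\|\Lambda(u_\varepsilon-u)\|\le3\varepsilon$. Take $\tau$ to be a small multiple of $|\log\varepsilon|$. Theorems 3 and 4 then give, respectively,
$$\|u_\varepsilon-u\|_{L^2(D)}\le\frac C{|\log\varepsilon|},\qquad\|u_\varepsilon-u\|_{L^2(D_T\cap\{x\in K\})}\le\frac{C\log|\log\varepsilon|}{|\log\varepsilon|}.$$
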